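\documentclass[aps,pre,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Var}{\mathrm{Var}\,}

\begin{document}

\title{Ballistic scaling of equilibrium correlations in the Toda chain at all temperatures and pressures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equilibrium space-time correlations of the conserved fields of the Toda chain scale ballistically at every temperature and every positive pressure, with the scaling functions predicted by generalized hydrodynamics. A proof was previously available only at sufficiently small pressure. The error is $O(t^{-1/2+\epsilon})$ for smooth spatial averages, and the scaling form already holds on windows of $t^{3/4+\epsilon}$ sites. The scaling functions are real analytic and are all expressed through one elementary integral. We also show that the integrated currents have Gaussian fluctuations and that the Drude weights saturate the Mazur bound. The proof maps the half-infinite chain onto an ideal gas, in which the charge carried by the first $n$ sites is exactly a sum of Fermi factors.
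\end{abstract}

\maketitle

\section{Introduction}

The spreading of equilibrium fluctuations distinguishes integrable chains from generic ones. For a generic anharmonic chain, fluctuating hydrodynamics predicts a heat peak and two sound peaks whose widths grow sublinearly in time \cite{NFH}. For the Toda chain, Kundu and Dhar \cite{KD} found in simulations that the correlations of stretch, momentum and energy have the ballistic form $C(x,t)\simeq t^{-1}F(x/t)$ in every regime they examined. They computed the correlations in the harmonic and hard-particle limits, and posed the problem of proving ballistic scaling. After rescaling, the equilibrium chain depends on a single parameter $\theta$, proportional to pressure over temperature. Their simulations range from $\theta=0.01$ to $\theta=400$.

Generalized hydrodynamics \cite{GHD} later gave a prediction for $F$, due to Doyon \cite{Doyon} and Spohn \cite{SpohnCorr}, which agrees well with molecular dynamics \cite{Mazzuca}. The closest rigorous work is that of Aggarwal and Nicoletti \cite{AN}, based on Aggarwal's analysis of quasiparticles \cite{A1,A2}. They proved that $tC(\xi t,t)$ converges to the predicted function as a distribution in $\xi$, and found the Gaussian limits of currents and of quasiparticle trajectories. Their results require $\theta$ to be sufficiently small, a condition used to invert a certain matrix, which they expect to be artificial. Their proof of the hydrodynamic limit \cite{AN2} also assumes small density.

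A related question concerns transport. The conserved charges give a lower bound on the long-time value of the total current correlation, the Drude weight \cite{Mazur}. This bound was studied for the Toda chain in \cite{Zotos,SY}. Generalized hydrodynamics assumes that it is an equality.

Here we treat all $\theta>0$ by a different method. We prove the following.

(i) The correlations of the stretch and of all the Lax charges scale ballistically, with error $O(t^{-1/2+\epsilon})$. The scaling form holds after averaging over only $t^{3/4+\epsilon}$ sites.

(ii) The velocity of the hydrodynamic modes has a strictly positive derivative in the spectral parameter. The scaling functions are therefore real analytic.

(iii) The integrated currents have a Gaussian limit, and a tagged particle diffuses with an explicit constant.

(iv) The Drude weights equal the Mazur bound formed from the stretch and the Lax charges.

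The starting point combines Moser's solution of the open chain \cite{Moser} with a theorem of Nakano, Trinh and Trinh \cite{NTT} on random Jacobi matrices. Together they turn the half-infinite thermal chain into an ideal gas, much as hard rods are mapped to free particles \cite{rods}. The relation between spectral weights and logarithmic potentials that we use is of Thouless type \cite{Thouless}, and a version of it is central to \cite{A1,AN2}. Positivity of the logarithmic energy is familiar from the continuum limit of the chain \cite{DM}. The new step is to write the charges as compensated Poisson sums, whose covariance obeys an exact identity. No localization estimate for eigenvectors is needed.

In Sec.~\ref{model} we define the model and state the theorems, and in Sec.~\ref{proof} we prove them. Sec.~\ref{conc} discusses what remains open. Three supporting arguments are given in the Appendix.

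\section{Toda chain: Model, definitions and statement of results}
\label{model}

The chain has Hamiltonian $\sum_x[p_x^2/2+(a/b)e^{-br_x}]$, where $r_x=q_{x+1}-q_x$ and $a,b>0$. It is prepared in the Gibbs state with temperature $T$, pressure $P>0$ and zero mean momentum. We use $br-\log(a/bT)$, $p/\sqrt T$ and $b\sqrt T\,t$ as the new stretch, momentum and time. The equations of motion become
\begin{equation}
\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=a_{x-1}^2-a_x^2,\qquad a_x=e^{-r_x/2}.
\label{eom}
\end{equation}
Initially all the $p_x$ and $a_x$ are independent. Each $p_x$ is a standard Gaussian, and each $a_x^2$ is Gamma distributed with unit scale and shape
\[
\theta=P/(bT).
\]
Averages over this state are written $\la\cdots\ra$. We work on the infinite chain, which is the limit of large rings and is stationary in space and time (Appendix~\ref{appdyn}).

{\bf Conserved fields}: The Lax matrix $L$ is symmetric and tridiagonal, with $L_{xx}=p_x$ and $L_{x,x+1}=a_x$ \cite{Flaschka}. For a real number $\alpha$ and a real polynomial $h$, we define a conserved field and its current by
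\begin{equation}
u(x,t)=\alpha r_x+h(L)_{xx}-\text{mean},\qquad
j_u(x,t)=-\alpha p_{x+1}+a_x\,h(L)_{x,x+1}-\text{mean}.
\label{fields}
\end{equation}
The Lax equation gives $\partial_tu(x,t)=j_u(x-1,t)-j_u(x,t)$. We study the correlations and the integrated fields
\begin{equation}
C_{u\tilde u}(x,t)=\la u(x,t)\tilde u(0,0)\ra,\qquad
\Phi_u(x,t)=\sum_{y=1}^{x}u(y,t)-\int_0^tj_u(0,s)\,ds,
\end{equation}
where $\sum_{y=1}^x$ means $-\sum_{y=x+1}^0$ if $x<0$.

The stretch has $\alpha=1$, $h=0$, and the momentum has $\alpha=0$, $h(\lambda)=\lambda$. The energy $e_x=p_x^2/2+a_x^2$ used in \cite{KD} differs from the field with $h=\lambda^2/2$ by a gradient. This changes $\Phi$ by $[a_x^2(t)-a_0^2(0)]/2$, which has bounded variance, so all the results below apply to $e_x$ as well.

{\bf Scaling functions}: With a prime denoting $\partial_\lambda$, let
\begin{equation}
W(\lambda)=\int_0^\infty\frac{e^{-\theta s+\frac12\lambda^2\tanh(s/2)}}{\sqrt{1-e^{-2s}}}\,ds,\qquad
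\sigma=\frac1{\sqrt{2\pi}\,W},\qquad
\rho=\partial_\theta\sigma,\qquad
\gamma=\frac\rho\sigma,\qquad
v=-\frac{\sigma'}{\rho}.
\label{W}
\end{equation}
Appendix~\ref{appW} shows that $\sigma/\theta$ is the known eigenvalue density of the high-temperature Gaussian beta ensemble. This density solves the thermodynamic Bethe ansatz equation \cite{Opper,ABG,SpohnGGE}:
\begin{equation}
\int\sigma\,d\lambda=\theta,\qquad
\log\sigma+\frac{\lambda^2}2-\cT\sigma=\text{const},\qquad
\cT g(\lambda)=2\int\log|\lambda-s|\,g(s)\,ds.
\label{tba}
\end{equation}
We also apply $\cT$ to measures. To the field (\ref{fields}) we attach the amplitude
\begin{equation}
f_u=-\alpha\gamma-\frac{(Q\sigma)'}{\sigma},\qquad\text{where}\quad
\lambda Q-Q'-2\int\frac{Q(\lambda)-Q(s)}{\lambda-s}\,\sigma(s)\,ds=h+\text{const}.
\label{amp}
\end{equation}
The second equation is triangular in the degree, and it determines the polynomial $Q$ uniquely. For stretch, momentum and energy one finds
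\begin{equation}
f_r=-\gamma,\qquad f_p=-\frac{\sigma'}\sigma,\qquad f_e=-\frac12\Big(1+\lambda\frac{\sigma'}\sigma\Big).
\end{equation}

\begin{proposition}\label{propW}
For every $\theta>0$,
\begin{equation}
\sigma=O(e^{-\lambda^2/4}),\qquad|\sigma'/\sigma|\le|\lambda|,\qquad
0<\gamma(0)\le\gamma(\lambda)=O(\log(2+|\lambda|)),\qquad|v|\le|\lambda|/2.
\label{bounds}
\end{equation}
The function $v$ is a real-analytic bijection of $\mathbb R$ with $v'>0$. The amplitudes satisfy
\begin{equation}
f_u-\cT(\sigma f_u)=h+{\rm const},\qquad\int\sigma f_u\,d\lambda=-\alpha.
\label{dress}
\end{equation}
\end{proposition}

The proof is in Appendix~\ref{appW}. We can therefore define the real-analytic functions
\begin{equation}
F_{u\tilde u}(\xi)=\int f_uf_{\tilde u}\,\delta(\xi-v)\,\rho\,d\lambda
=\frac{f_uf_{\tilde u}\,\rho}{v'}\bigg|_{\lambda=v^{-1}(\xi)}.
\label{F}
\end{equation}
By Eq.~(\ref{dress}), $f_u$ is the dressed charge of generalized hydrodynamics and $v$ is the effective velocity in sites per unit time. Thus Eq.~(\ref{F}) is the prediction of \cite{SpohnCorr}.

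{\bf Results}: In the following statements $\theta>0$ and $\epsilon>0$ are arbitrary. Constants may depend on $\theta$, $\epsilon$, the fields and the test function.

\begin{theorem}\label{thm1}
Let $u,\tilde u$ be conserved fields and let $t\to\infty$.

(a) If $\phi\in C^2(\mathbb R)$ and $\phi''$ grows at most polynomially, then
\begin{equation}
\sum_x\phi(x/t)\,C_{u\tilde u}(x,t)=\int\phi(\xi)F_{u\tilde u}(\xi)\,d\xi+O(t^{-1/2+\epsilon}).
\end{equation}

(b) If $\phi\in C^2(\mathbb R)$ has compact support and integral one, then for fixed $\xi$ and $1\le w\le t$,
\begin{equation}
\frac1w\sum_x\phi\Big(\frac{x-\xi t}{w}\Big)\,t\,C_{u\tilde u}(x,t)=F_{u\tilde u}(\xi)+O\Big(\frac wt+\frac{t^{3/2+\epsilon}}{w^2}\Big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
As $R\to\infty$, uniformly for sites $x,\tilde x$ and times $t,\tilde t$ in $[-R,R]$,
\begin{equation}
\la\Phi_u(x,t)\Phi_{\tilde u}(\tilde x,\tilde t)\ra
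=\frac12\int f_uf_{\tilde u}\Big(|x-vt|+|\tilde x-v\tilde t|-|x-\tilde x-v(t-\tilde t)|\Big)\rho\,d\lambda+O(R^{1/2+\epsilon}).
\label{cov}
\end{equation}
The variables $R^{-1/2}\Phi_u(\lfloor R\xi\rfloor,R\tau)$, indexed by $(u,\xi,\tau)$, converge in finite-dimensional distributions to the centered Gaussian field whose covariance is the leading term of Eq.~(\ref{cov}).
\end{theorem}

Since $\Phi_r(0,t)=q_1(t)-q_1(0)$, a tagged particle has mean square displacement $t\int\gamma^2|\sigma'|\,d\lambda+O(t^{1/2+\epsilon})$. Its diffusion was proved for small $\theta$ in \cite{AN}, and studied by hydrodynamic arguments and simulation in \cite{Chahal}.

For centered local fields, write $\la\!\la A,B\ra\!\ra=\sum_x\la A(x,0)B(0,0)\ra$.

\begin{corollary}\label{cor}
The total current correlation $\Gamma_u(s)=\sum_x\la j_u(x,s)j_u(0,0)\ra$ satisfies
\begin{equation}
\frac2{t^2}\int_0^t(t-s)\Gamma_u(s)\,ds=\mathcal D_u+O(t^{-1/2+\epsilon}),\qquad
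\mathcal D_u=\int v^2f_u^2\,\rho\,d\lambda
=\sup_{\tilde u\ne0}\frac{\la\!\la j_u,\tilde u\ra\!\ra^2}{\la\!\la\tilde u,\tilde u\ra\!\ra}.
\end{equation}
The supremum runs over the fields (\ref{fields}) and is the Mazur bound.
\end{corollary}

{\bf Comparison with earlier observations}: As $\theta\to0$, Eq.~(\ref{W}) gives $\theta\gamma\to1$, $v/\theta\to\lambda$, $f_p\to\lambda$ and $f_e\to(\lambda^2-1)/2$, while $\rho$ tends to the standard Gaussian. Eq.~(\ref{F}) then reduces to the hard-particle formulas of \cite{Jepsen,KD}.

For any $\theta$, nonzero fields have nonzero analytic amplitudes, so $F_{u\tilde u}$ never vanishes identically. Hence no choice of normal modes built from stretch, momentum and energy removes the cross correlations. This explains their persistence in the simulations of \cite{KD}.

\section{Proof of ballistic scaling for correlations of conserved quantities}
\label{proof}

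{\bf The half-infinite chain as an ideal gas}: We keep the same initial data, with $q_0(0)=0$, and evolve only the particles $x\ge1$, with no force on particle $1$ from the left. Far from the boundary this motion agrees with that of the infinite chain (Appendix~\ref{appdyn}). Until we return to the infinite chain, $L$, $q$ and $r$ refer to the half-infinite one.

Let $\mu_t$ be $e^{-q_1(t)}$ times the spectral measure of $L(t)$ at site $1$. Theorem 1.2 of \cite{NTT} concerns a half-infinite Jacobi matrix with independent entries, standard Gaussian on the diagonal and square roots of Gamma$(\theta)$ variables off it. It states that the spectral measure is a Dirichlet process with base law $\sigma/\theta$ and concentration $\theta$. The factor $e^{-q_1(0)}=a_0^2(0)$ is an independent Gamma$(\theta)$ variable, so $\mu_0$ is a gamma process with shape measure $\sigma$ \cite{Ferguson}. Moser's solution gives $\mu_t=e^{-\lambda t}\mu_0$ (Appendix~\ref{appdyn}). Together these say that
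\begin{equation}
\mu_t=\sum_ie^{-y_i-\lambda_it}\,\delta_{\lambda_i},
\label{gas}
\end{equation}
where the points $z_i=(\lambda_i,y_i)$ form a Poisson process $\Xi$ on $\mathbb R^2$ with intensity
\[
dz=\sigma(\lambda)\,e^{-e^{-y}}\,d\lambda\,dy.
\]
One may regard $y_i+\lambda_it$ as the position of a free particle.

For a function $G$ of $\Xi$, let $D_zG=G(\Xi\cup z)-G(\Xi)$. We use the Mecke formula, its analogue for pairs of distinct points, and the Poincar\'e inequality \cite{LP}:
\begin{equation}
\Big\la\sum_iU(z_i;\Xi\setminus z_i)\Big\ra=\int\la U(z;\Xi)\ra\,dz,\qquad
\Var G\le\int\la(D_zG)^2\ra\,dz.
\label{poisson}
\end{equation}
They hold for nonnegative or integrable $U$, and for square-integrable $G$.

{\bf Conventions}: Fix $0<\delta<1/3$, let $N$ be large, and consider
\begin{equation}
N\le n\le3N,\qquad|t|\le N^{1-\delta}.
\label{range}
\end{equation}
In estimates we give the spectral variables $\lambda,\lambda'$ the law $\sigma/\theta$, independently of each other and of $\Xi$. The norm $\|\cdot\|_k$ is the $L^k$ norm over all these variables, while $\la\cdots\ra$ and $\Var$ refer to $\Xi$ alone.

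For deterministic $B>0$ we write $A\prec B$, or $A=O_\prec(B)$, if $\|A\|_k=O(N^\epsilon B)$ for all finite $k$ and all $\epsilon>0$, uniformly in the range (\ref{range}). Such bounds can be multiplied, and they survive averaging over any of the variables. Polynomials in $\lambda$ and $\log|\lambda-\lambda'|$ are $O_\prec(1)$.

Let $L_n$ be the upper left $n\times n$ block of $L=L(t)$, and let $\Tr_n$ be the sum of the first $n$ diagonal entries. Appendix~\ref{appdyn} gives, at time $t$,
\begin{equation}
\|L_n\|,\ a_n,\ r_{n-1},\ r_n\prec1,\qquad q_{n+1}\prec N.
\label{apriori}
\end{equation}

{\bf The Fermi level}: Let $\psi_0,\psi_1,\dots$ be the orthonormal polynomials of $\mu_t$, and set $\bm\psi=(\psi_0,\dots,\psi_{n-1})$. Define
\begin{equation}
Z(\lambda)=\log|\bm\psi(\lambda)|^2-\lambda t,\qquad
\nu(d\lambda)=|\bm\psi(\lambda)|^2\mu_t(d\lambda).
\end{equation}
The measure $\nu$ has mass $n$, and $\nu(h):=\int h\,d\nu=\Tr_nh(L)$. Our first lemma expresses $Z$ through $\nu$.

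\begin{lemma}\label{lem1}
We have $Z\prec N$ and
\begin{equation}
Z(\lambda)=q_{n+1}+\cT\nu(\lambda)-\lambda t+O_\prec(1).
\label{thouless}
\end{equation}
\end{lemma}

\begin{proof}
The three-term recurrence gives $(\lambda-L_n)\bm\psi=a_n\psi_n\mathbf e_n$ and $\psi_n^2=e^{q_{n+1}}\det(\lambda-L_n)^2$, where $\mathbf e_n$ is the last basis vector. Hence
\[
\log|\bm\psi|^2=q_{n+1}+2\log|\det(\lambda-L_n)|-r_n+2\log|(\lambda-L_n)^{-1}\mathbf e_n|.
\]
The singular values of $\lambda-L_n$ lie between ${\rm dist}(\lambda,{\rm spec}\,L_n)$ and $|\lambda|+\|L_n\|$. Since $\sigma$ is bounded, the distance is below $\eta$ with probability $O(n\eta)$. So the last two terms are $O_\prec(1)$, and $Z\prec N$.

It remains to replace $2\log|\det(\lambda-L_n)|$ by $\cT\nu$. Let $L^*$ be $L$ with $a_n$ set to zero, and put
\[
S(\eta)=\Tr_n\big[\log|\lambda+i\eta-L|-\log|\lambda+i\eta-L^*|\big].
\]
We need $S(0)\prec1$. The matrix $L-L^*$ has rank two and trace norm $2a_n$. The difference of the two resolvents therefore has trace norm at most $\min(4/\eta,2a_n/\eta^2)$, and this bounds $|dS/d\eta|$. Since $S(\infty)=0$, we get $|S(\eta)|\le4\log(1/\eta)+2a_n$ for $\eta\le1$.

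The function $\log|\lambda+i\eta|-\log|\lambda|$ has norm $O(\eta^{1/k})$ in $L^k(d\lambda)$. By Minkowski's inequality, $\|S(0)-S(\eta)\|_k=O(n\eta^{1/k})$. Taking $\eta=N^{-k}$ completes the proof.
\end{proof}

{\bf Adding one particle}: Let $\chi(s)=1/(1+e^{-s})$. Let $c$ be the cosine of the angle between $\bm\psi(\lambda)$ and $\bm\psi(\lambda')$, and set $\Lambda(\lambda,\lambda')=-\log(1-c^2)$.

\begin{lemma}\label{lem2}
For $z=(\lambda,y)$,
\begin{equation}
D_zZ(\lambda')=\log\big[1-c^2\chi(Z(\lambda)-y)\big].
\label{add}
\end{equation}
Moreover $0\le-D_zZ(\lambda')\le\Lambda\,\chi(Z(\lambda)-y)$, and $\Lambda\prec1$.
\end{lemma}

\begin{proof}
Adding $z$ changes the Gram matrix of $\psi_0,\dots,\psi_{n-1}$ from $1$ to $1+e^{-y-\lambda t}\bm\psi(\lambda)\bm\psi(\lambda)^{\sf T}$. The new value of $|\bm\psi(\lambda')|^2$ is the quadratic form of the inverse Gram matrix at $\bm\psi(\lambda')$. Inverting this rank-one perturbation gives Eq.~(\ref{add}). The inequality follows because $-\log(1-c^2\chi)$ is convex in $\chi\in[0,1]$.

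To bound $\Lambda$, let $\mathbf w,\mathbf w'$ be the unit vectors along $\bm\psi(\lambda),\bm\psi(\lambda')$. Let $\Pi$ set the last coordinate to zero, and put $A=|\lambda|+|\lambda'|+\|L_n\|$. The recurrence says that
\[
\Pi(\lambda-L_n)\mathbf w=0,\qquad\Pi(\lambda'-L_n)\mathbf w'=0.
\]
The first equation gives $a_{n-1}|w_n|\le A|\Pi\mathbf w|$. Since $a_{n-1}\le A$, it follows that $a_{n-1}^2\le2A^2|\Pi\mathbf w|^2$. The two equations together give
\[
\Pi(\lambda'-L_n)(c\mathbf w-\mathbf w')=c(\lambda'-\lambda)\Pi\mathbf w,
\]
and $|c\mathbf w-\mathbf w'|^2=1-c^2$. Hence $c^2(\lambda-\lambda')^2a_{n-1}^2\le2A^4(1-c^2)$, that is,
\[
\Lambda\le\log\Big[1+\frac{2A^4e^{r_{n-1}}}{(\lambda-\lambda')^2}\Big].
\]
This is $O_\prec(1)$ by Eq.~(\ref{apriori}).
\end{proof}

Now put $\lambda'=\lambda$ in Eq.~(\ref{add}), so that $c=1$. The weight of the added point in $\nu$ is $e^{Z+D_zZ-y}=\chi(Z(\lambda)-y)$. We obtain the exact formula
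\begin{equation}
\nu(f)=\sum_iU(z_i;\Xi\setminus z_i),\qquad U(z;\Xi)=f(\lambda)\,\chi\big(Z(\lambda)-y\big).
\label{fermi}
\end{equation}
Thus a particle contributes to the first $n$ sites with a Fermi factor, whose level $Z$ is set by the other particles.

The functions $\chi(s)$ and $e^{-e^{-s}}$ differ from the unit step by at most $e^{-|s|}$. Writing $Z_\pm=\max(\pm Z,0)$, we therefore have, uniformly in $Z$ and $\tilde Z$,
\begin{equation}
\Psi(Z):=\int\chi(Z-y)e^{-e^{-y}}dy=Z_++O(1),\qquad
\int\chi(Z-y)\chi(\tilde Z-y)e^{-e^{-y}}dy=\min(Z,\tilde Z)_++O(1).
\label{steps}
\end{equation}
By the Mecke formula, the mean of $\nu$ has density $\sigma m$, where $m(\lambda)=\la\Psi(Z(\lambda))\ra$.

{\bf Position of the Fermi level}: We compare $Z$ with
\[
Z^0=\gamma\,(n-vt)=-nf_r-tf_p.
\]
By Eq.~(\ref{dress}),
\begin{equation}
Z^0=\text{const}+\cT(\sigma Z^0)-\lambda t,\qquad\int\sigma Z^0\,d\lambda=n.
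\label{Z0}
\end{equation}
By Eq.~(\ref{bounds}),
\begin{equation}
Z^0\ge\gamma(0)N/2\qquad\text{for }|\lambda|\le N^\delta.
\label{positive}
\end{equation}
The set $|\lambda|>N^\delta$ has $\sigma$-measure smaller than any power of $N$. All our integrands are $O_\prec$ of a power of $N$, so this set contributes negligibly by the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem3}
We have $\|Z-Z^0\|_4\prec\sqrt N$ and $\|Z_-\|_2\prec1$.
\end{lemma}

\begin{proof}
We first bound the fluctuation $G=Z(\lambda')-\la Z(\lambda')\ra$. By Lemmas~\ref{lem1} and \ref{lem2}, for $k=2,4$,
\[
B_k:=\int|D_zG|^kdz\le\int\Lambda(\lambda,\lambda')^k\,\Psi(Z(\lambda))\,\sigma(\lambda)\,d\lambda\prec N.
\]
We apply the Poincar\'e inequality to $G$ and to $G^2$, using $D_z(G^2)=2GD_zG+(D_zG)^2$. This gives
\[
\la G^4\ra\le\la B_2\ra^2+8\la G^2B_2\ra+2\la B_4\ra.
\]
Here $\la G^4\ra$ is finite for almost every $\lambda'$, and $8G^2B_2\le G^4/2+32B_2^2$. It follows that
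\begin{equation}
\|Z-\la Z\ra\|_4\prec\sqrt N.
\label{fluct}
\end{equation}

We next locate the mean. Put $\Delta=m-Z^0$. Since $\nu$ has mass $n$, we have $\int\sigma\Delta\,d\lambda=0$. Averaging Eq.~(\ref{thouless}) and subtracting Eq.~(\ref{Z0}) gives
\begin{equation}
\la Z\ra-Z^0=c_0+\cT(\sigma\Delta)+O_\prec(1),
\label{mean}
\end{equation}
where $c_0$ does not depend on $\lambda$. By Eq.~(\ref{steps}), the left side equals $\Delta-\la Z_-\ra+O(1)$.

Multiply Eq.~(\ref{mean}) by $\sigma\Delta$ and integrate. The constant drops out. The logarithmic term is nonpositive, because $\int g\,\cT g\,d\lambda=-\int|\hat g(k)|^2dk/|k|$ when $g$ has integral zero. This sign is what makes a smallness condition on $\theta$ unnecessary. We find
\[
\int\sigma\Delta^2d\lambda\le\int\sigma\Delta\la Z_-\ra\,d\lambda+\|\Delta\|_2\,O_\prec(1).
\]
To bound the first term on the right, write
\[
\Delta\la Z_-\ra=\la Z_+\ra\la Z_-\ra+\big(O(1)-Z^0\big)\la Z_-\ra.
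\]
The last term is nonpositive for $|\lambda|\le N^\delta$, by Eq.~(\ref{positive}). The identity $\Var Z=\Var Z_++\Var Z_-+2\la Z_+\ra\la Z_-\ra$ bounds the other term by $\Var Z$. Eq.~(\ref{fluct}) now yields $\|\Delta\|_2\prec\sqrt N$.

By the Cauchy--Schwarz inequality, $\cT(\sigma\Delta)=O(\|\Delta\|_2\log(2+|\lambda|))\prec\sqrt N$. Eqs.~(\ref{fluct}) and (\ref{mean}) then give $\|Z-Z^0-c_0\|_4\prec\sqrt N$, and so
\[
n=\int\sigma m\,d\lambda=\int\sigma\,(Z^0+c_0)_+\,d\lambda+O_\prec(\sqrt N).
\]
The last integral is nondecreasing in $c_0$. It equals $n+o(1)$ at $c_0=0$, and has slope at least $\theta/2$ for $c_0>-\gamma(0)N/2$. Hence $c_0\prec\sqrt N$, which proves the first claim. The second follows from Eq.~(\ref{positive}), since $Z_-\le(Z-Z^0)^2/Z^0$ wherever $Z^0>0$.
\end{proof}

{\bf Charges as compensated sums}: Take $f=f_u$ in Eq.~(\ref{fermi}) and define
\begin{equation}
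M=\sum_iU(z_i;\Xi\setminus z_i)-\int U(z;\Xi)\,dz=\nu(f_u)-\int f_u\,\Psi(Z)\,\sigma\,d\lambda.
\end{equation}
Its mean is zero by the Mecke formula. We write $\Psi(Z)=Z+Z_-+O(1)$ and use Lemmas~\ref{lem1} and \ref{lem3}. Up to a deterministic term and an error of $L^2$ norm $O_\prec(1)$, this shows that $M$ equals
\[
\nu\big(f_u-\cT(\sigma f_u)\big)-q_{n+1}\int\sigma f_u\,d\lambda.
\]
By Eq.~(\ref{dress}), this is the accumulated charge $H_u(n,t)=\alpha q_{n+1}+\Tr_nh(L)$ plus a deterministic term. Therefore
\begin{equation}
\|H_u(n,t)-\la H_u(n,t)\ra-M\|_2\prec1.
\label{HM}
\end{equation}

Let a tilde mark the same objects for $(\tilde u,\tilde n,\tilde t)$, also in the range (\ref{range}). They are functions of the same process $\Xi$. We expand $M\tilde M$ and apply the Mecke formula to single points and to pairs. The result is the standard isometry for such sums,
\begin{equation}
\la M\tilde M\ra=\int\la U(z)\tilde U(z)\ra\,dz+\iint\la D_{z'}U(z)\;D_z\tilde U(z')\ra\,dz\,dz'.
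\label{iso}
\end{equation}
Every term in the expansion converges absolutely, because adding a point decreases $|U|$ and $\int|U|\,dz\prec N$.

By Lemma~\ref{lem2},
\[
|D_{z'}U(z)|\le|f_u(\lambda)|\,\big[\chi(Z(\lambda)-y)-\chi(Z(\lambda)-\Lambda-y)\big].
\]
The bracket does not depend on $y'$, and its integral over $y$ is exactly $\Lambda$. The other factor in Eq.~(\ref{iso}) obeys the same bound with the two points exchanged. The double integral is thus bounded in absolute value by
\[
\iint|f_u(\lambda)f_{\tilde u}(\lambda')|\,\la\Lambda\tilde\Lambda\ra\,\sigma(\lambda)\sigma(\lambda')\,d\lambda\,d\lambda'\prec1.
\]

In the single integral we use Eq.~(\ref{steps}), and then replace $Z,\tilde Z$ by $Z^0,\tilde Z^0$ using Lemma~\ref{lem3}. In particular $\|M\|_2\prec\sqrt N$. With Eq.~(\ref{HM}) and $\sigma\gamma=\rho$, we arrive at
\begin{equation}
{\rm Cov}\big(H_u(n,t),H_{\tilde u}(\tilde n,\tilde t)\big)
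=\int f_uf_{\tilde u}\,\min(n-vt,\ \tilde n-v\tilde t)\,\rho\,d\lambda+O_\prec(\sqrt N).
\label{Hcov}
\end{equation}

{\bf Proof of Theorem~\ref{thm2}}: Choose $N=\lceil R^{1/(1-\delta)}\rceil$. By the continuity equation, the centered increment $H_u(2N+x,t)-H_u(2N,0)$ is the integrated field $\Phi_u(x,t)$ of the half-infinite chain, with the origin moved to site $2N$. By Lemma~\ref{lemloc}, it differs in $L^2$ from the same quantity for the infinite chain by less than any power of $N$. Eq.~(\ref{cov}) now follows from Eq.~(\ref{Hcov}) and the identity
\[
\min(s,\tilde s)-\min(s,0)-\min(0,\tilde s)=\tfrac12(|s|+|\tilde s|-|s-\tilde s|),
\]
since $\delta$ can be taken arbitrarily small.

For the Gaussian limit, let $M^0$ be the compensated sum built from the deterministic function $U^0=f_u(\lambda)\chi(Z^0-y)$. Applying Eq.~(\ref{iso}) to $U-U^0$ gives
\[
\la(M-M^0)^2\ra\le\int f_u^2\,\la|Z-Z^0|\ra\,\sigma\,d\lambda+O_\prec(1)\prec\sqrt N.
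\]
This is $o(R)$, so we may replace each centered $H_u$ by its $M^0$. The joint cumulants of order $k\ge2$ of such Poisson sums are $\int U^0_1\cdots U^0_k\,dz=O(N)$. Since $\delta<1/3$, we have $N=o(R^{3/2})$. After rescaling, all cumulants of order three and higher tend to zero, and the covariances converge by Eq.~(\ref{cov}). \qed

{\bf Proof of Theorem~\ref{thm1}}: We drop the indices of $C$ and $F$, and set $\ell=\lceil t^{1+\delta}\rceil$. By translation invariance,
\[
\sum_y(2\ell-|x-y|)_+\,C(y,t)=\big\la[\Phi_u(x,t)-\Phi_u(x-2\ell,t)]\,[\Phi_{\tilde u}(0,0)-\Phi_{\tilde u}(-2\ell,0)]\big\ra.
\]
Theorem~\ref{thm2} with $R=3\ell$ therefore gives, for integers $|x|\le\ell$,
\begin{equation}
\sum_y(2\ell-|x-y|)_+\,C(y,t)=\int(2\ell-|x-\xi t|)_+\,F(\xi)\,d\xi+O(\ell^{1/2+\delta}).
\label{tent}
\end{equation}
This extends to real $x$, because the left side is linear between integers and the integral is Lipschitz in $x$, uniformly in $t$.

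For a $C^2$ function $g$ supported in $[-\ell,\ell]$,
\[
-\frac12\int g''(x)\,(2\ell-|x-y|)_+\,dx=g(y)-\frac12g(y-2\ell)-\frac12g(y+2\ell).
\]
The last two terms vanish for $|y|<\ell$, and they are bounded by $\ell\int|g''|$. The region $|y|\ge\ell/2$ contributes less than any power of $t$, even against polynomial weights. For $C$ this follows from Eq.~(\ref{decay}). For $F$ it holds because $|F(\xi)|\,d\xi$ has Gaussian tails, by Eq.~(\ref{bounds}). Integrating Eq.~(\ref{tent}) against $-g''/2$ thus gives
\begin{equation}
\sum_xg(x)C(x,t)=\int g(\xi t)F(\xi)\,d\xi+O\Big(\ell^{1/2+\delta}\int|g''|\,dx\Big).
\end{equation}

For (a), take $g(x)=\phi(x/t)\zeta(x/\ell)$, where $\zeta$ is smooth, supported in $[-1,1]$ and equal to one on $[-1/2,1/2]$. The part removed by $\zeta$ is negligible, and $\int|g''|=O(t^{-1+\kappa\delta})$ with $\kappa$ depending only on $\phi$.

For (b), take $g(x)=(t/w)\phi((x-\xi t)/w)$. Then $\int|g''|=O(t/w^2)$, and the leading term is $F(\xi)+O(w/t)$ because $F$ is smooth. In both cases we finish by taking $\delta$ small. \qed

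\section{Conclusion}
\label{conc}

We have proved the ballistic scaling observed in \cite{KD} for every thermal state of the Toda chain, removing the small-pressure condition of \cite{AN}. The proof also gives a power-law error, convergence on windows much narrower than $t$, and the exact Drude weights. Its main ingredients are the Fermi-factor formula (\ref{fermi}) and the sign of the logarithmic energy.

Several questions remain open. We have not proved convergence of $tC(x,t)$ at a single site, and we do not claim that the exponents $1/2$ and $3/4$ are optimal. Our estimates are not uniform in $\theta$, so they do not describe the crossover to the oscillating correlations of the harmonic chain. We have also not extended the results of \cite{AN} on individual quasiparticle trajectories. Finally, Eqs.~(\ref{add}) and (\ref{fermi}) do not depend on the form of $\sigma$, which suggests that the method may apply to generalized Gibbs ensembles.

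\appendix

\section{Properties of the scaling functions}
\label{appW}

{\bf The integral representation}: In \cite{ABG,NTT} the density is $\sigma/\theta$, with
\[
\sigma(\lambda)=\frac{\Gamma(\theta)\,e^{-\lambda^2/2}}{\sqrt{2\pi}\,|I(\lambda)|^2},\qquad
I(\lambda)=\int_0^\infty s^{\theta-1}e^{i\lambda s-s^2/2}\,ds.
\]
In the double integral for $|I|^2$, change variables to $k=s-s'$ and $m=ss'$. The Jacobian is
\[
(k^2+4m)^{-1/2}=(2\pi)^{-1/2}\int_0^\infty w^{-1/2}e^{-w(k^2+4m)/2}\,dw.
\]
Integrating over $k$ and $m$ gives
\[
|I|^2=\Gamma(\theta)\int_0^\infty\frac{e^{-\lambda^2/[2(1+w)]}}{(1+2w)^\theta\sqrt{w(1+w)}}\,dw.
\]
The substitution $1+2w=e^s$ yields $e^{\lambda^2/2}|I|^2/\Gamma(\theta)=W$, in agreement with Eq.~(\ref{W}). We now prove Proposition~\ref{propW}.

{\bf Bounds and dressing}: Let $[\cdots]$ be the average over $s$ with the normalized integrand of $W$. Then
\[
\gamma=[s],\qquad f_p=\lambda\,[\tanh(s/2)],\qquad v=\lambda\,\frac{[\tanh(s/2)]}{[s]}.
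\]
These functions are real analytic. We see that $|f_p|\le|\lambda|$, that $v$ is odd, and that $0<v<\lambda/2$ for $\lambda>0$. Both averages increase with $|\lambda|$, since increasing functions of $s$ are positively correlated. In particular $\gamma\ge\gamma(0)>0$.

Restricting the integral to $s\ge2$ gives $\sigma=O(e^{-\lambda^2/4})$. Jensen's inequality gives $e^{\theta\gamma/2}\le[e^{\theta s/2}]=O(e^{\lambda^2/2})$, so $\gamma=O(1+\lambda^2)$. These bounds are locally uniform in $\theta$. They allow us to differentiate Eq.~(\ref{tba}) in $\theta$ and in $\lambda$:
\[
\int\rho\,d\lambda=1,\qquad\gamma-\cT\rho=\text{const},\qquad\cT\sigma'=\frac{\sigma'}\sigma+\lambda.
\]
The first two identities prove Eq.~(\ref{dress}) for the stretch. They also give $\gamma=O(\log(2+|\lambda|))$, and hence $v\to\pm\infty$ as $\lambda\to\pm\infty$. Since $\cT(g')(\lambda)=2\,{\rm p.v.}\!\int g(s)\,ds/(\lambda-s)$, the third identity gives
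\[
\cT\big((Q\sigma)'\big)=Q\Big(\frac{\sigma'}\sigma+\lambda\Big)-2\int\frac{Q(\lambda)-Q(s)}{\lambda-s}\,\sigma(s)\,ds.
\]
With Eq.~(\ref{amp}), this proves Eq.~(\ref{dress}) for all fields.

{\bf Monotonicity of the velocity}: Integration by parts shows that $I''+\lambda I'+\theta I=0$. Thus $Y=e^{\lambda^2/4}I/\sqrt{\Gamma(\theta)}$ solves $Y''=(\lambda^2/4+1/2-\theta)Y$, and $W=|Y|^2$. The Wronskian ${\rm Im}(\bar YY')$ is constant. Evaluating it at $\lambda=0$ with the duplication formula gives $\sqrt{\pi/2}$. Hence
\[
2WW''-W'^2-(\lambda^2+2-4\theta)W^2=2\pi.
\]
Since $f_p=W'/W$, this reads $2f_p'+f_p^2-(\lambda^2+2-4\theta)=2\pi/W^2$. Differentiating in $\lambda$ and in $\theta$ gives
\[
f_p''+f_pf_p'+\frac{2\pi}{W^2}f_p=\lambda,\qquad
\gamma''+f_p\gamma'+\frac{2\pi}{W^2}\gamma=2.
\]
Multiply the first equation by $\gamma$ and the second by $f_p$, and subtract. As $f_p'\gamma-f_p\gamma'=\gamma^2v'$, we obtain
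\[
(W\gamma^2v')'=W\gamma\,(\lambda-2v).
\]
The right side is positive for $\lambda>0$, and $v'(0)>0$. Since $v'$ is even, $v'>0$ everywhere. \qed

\section{Dynamics of the infinite and half-infinite chains}
\label{appdyn}

Estimates of the following kind are standard \cite{LLL,A1}. We include the version we need. Let $J$ be $\mathbb Z$ or $\{1,2,\dots\}$. For $x\in J$, let $\omega_x^d=(p_x,a_x,r_x)$ be evolved in the finite open chain on $J\cap[x-d,x+d]$, from the given initial data.

\begin{lemma}\label{lemloc}
As $d\to\infty$, the $\omega_x^d$ converge to a solution $\omega_x$ of the chain on $J$. For all $\delta>0$ and all finite $k,m$,
\[
\Big\|\sup_{|s|\le t}|\omega_x(s)-\omega_x^d(s)|\Big\|_k=O(d^{-m}),
\]
uniformly in $x$, $t\ge0$ and $d\ge(2+t)^{1+\delta}$. For $J=\mathbb Z$ the solution is also the limit of large rings, and it is stationary in space and time.
\end{lemma}

\begin{proof}
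Compare the chains of radii $d$ and $d'\in[d,2d]$. Let $A$ be three times the largest initial value of $|p_y|$ or $a_y$ with $|y-x|\le2d$. The spectrum of each Lax matrix is conserved, so all its entries stay bounded by $A$.

Let $E_i(s)$ be the largest difference between the values of $p_y$ or $a_y$ in the two chains, over $|y-x|\le i$. Eq.~(\ref{eom}), with $\dot a_y=a_y(p_y-p_{y+1})/2$, gives $E_i(s)\le4A|\int_0^sE_{i+1}|$ for $i<d$. Also $E_i\le2A$ for $i\le d$. Iterating,
\[
\sup_{|s|\le t}E_1(s)\le2A\min\Big\{1,\frac{(4At)^{d-1}}{(d-1)!}\Big\}.
\]
This is at most $2^{2-d}A$ unless $8eAt>d-1$. We have ${\rm Prob}(A>s)=O(de^{-\kappa s^2})$ for some $\kappa>0$, and $d/t\ge d^{\delta/(1+\delta)}$. So the difference is $O(d^{-m})$ in every $L^k$. Integrating $p_{x+1}-p_x$ gives the same bound for $r_x$. Summing over $d,2d,4d,\dots$ proves convergence and the estimate.

The same comparison applies to windows with different centers, and to a ring and an open chain on the same sites. The limit is therefore independent of these choices, and it solves the equations of motion. The ring dynamics preserves the product measure and commutes with shifts, which gives stationarity.
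\end{proof}

{\bf Consequences}: Take $d=\lfloor|x|/2\rfloor$ with $|x|$ large. The resulting approximation to $u(x,t)$ is independent of $\tilde u(0,0)$. Hence, for all $m$ and $\delta>0$,
\begin{equation}
C_{u\tilde u}(x,t)=O(|x|^{-m})\qquad\text{for }|x|\ge(2+|t|)^{1+\delta}.
\label{decay}
\end{equation}
The same holds for correlations involving currents.

For the half-infinite chain in the range (\ref{range}), take $d=\lfloor N/2\rfloor$. Since $A\prec1$, we get $p_x,a_x\prec1$ uniformly in $x$. This bound holds for all moments, so it passes to the maximum over $x\le3N$ and gives $\|L_n\|\prec1$. It also gives $q_{n+1}(t)=\sum_{x=0}^nr_x(0)+\int_0^tp_{n+1}\,ds\prec N$.

Around sites $x\ge N-1$, the infinite and half-infinite chains have the same approximating chains, so they agree up to $O(N^{-m})$. Stationarity of the infinite chain then gives $r_{n-1},r_n\prec1$. This proves Eq.~(\ref{apriori}).

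{\bf Evolution of the spectral measure}: For the open chain on $\{1,\dots,d\}$, the Lax equation gives
\[
\frac{d}{dt}\big[e^{-q_1}h(L)_{11}\big]=-e^{-q_1}\big(Lh(L)\big)_{11}.
\]
This is Moser's solution $\mu_t^d=e^{-\lambda t}\mu_0^d$ \cite{Moser}.

The measure $\mu_0^d$ is the $d$-point Gauss quadrature of $\mu_0$. Its moments of order below $2d$ are those of $\mu_0$. Its higher even moments are at most those of $\mu_0$, by the quadrature error formula. Almost surely $\mu_0$ has all exponential moments, because its mean is $\sigma\,d\lambda$.

Expanding $e^{-\lambda t}$ and using dominated convergence, we see that the moments of $\mu_t^d$ tend to those of $e^{-\lambda t}\mu_0$. By Lemma~\ref{lemloc} they also tend to $e^{-q_1(t)}(L(t)^k)_{11}$. The measure $e^{-\lambda t}\mu_0$ is determined by its moments. Hence $L(t)$ is essentially self-adjoint and $\mu_t=e^{-\lambda t}\mu_0$.

\section{Sum rules and the Mazur bound}

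We prove Corollary~\ref{cor}. The continuity equation, stationarity and Eq.~(\ref{decay}) give the usual sum rules \cite{KD},
\[
\sum_xC_{u\tilde u}=\la\!\la u,\tilde u\ra\!\ra,\qquad
\frac d{dt}\sum_xx\,C_{u\tilde u}=\la\!\la j_u,\tilde u\ra\!\ra,\qquad
\frac{d^2}{dt^2}\sum_xx^2C_{uu}=2\Gamma_u(t).
\]
Integrating the last one twice and using Theorem~\ref{thm1}(a) with $\phi=\xi^2$ proves the asymptotic formula. The choices $\phi=1$ and $\phi=\xi$ give
\[
\la\!\la u,\tilde u\ra\!\ra=\int f_uf_{\tilde u}\,\rho\,d\lambda,\qquad
\la\!\la j_u,\tilde u\ra\!\ra=\int vf_uf_{\tilde u}\,\rho\,d\lambda.
\]
The Mazur bound is therefore the squared norm of the projection of $vf_u$ onto the closed span of the amplitudes in $L^2(\rho)$. It remains to show that this span is the whole space.

Suppose that $g\in L^2(\rho)$ is orthogonal to every amplitude. Then $\int g\gamma\,(Q\sigma)'\,d\lambda=0$ for every polynomial $Q$. By Eq.~(\ref{bounds}), the function $k\mapsto\int g\gamma\,(e^{ik\lambda}\sigma)'\,d\lambda$ is entire, and all its Taylor coefficients vanish. Hence $\sigma\,(g\gamma)'=0$ as a distribution, so $g\gamma$ is constant. Orthogonality to $f_r=-\gamma$ says that $\int g\gamma\,\rho\,d\lambda=0$. The constant is thus zero, and $g=0$. \qed

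\end{document}
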